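\documentclass[reqno]{amsart}
\usepackage{amssymb,mathtools,hyperref}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\osc}{osc}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\def\R{\mathbb R}
\def\p{\partial}
\def\om{\omega}
\def\Om{\Omega}
\def\ep{\epsilon}
\def\uX{\underline X}
\def\ux{\underline\xi}
\def\sn{\mathsf n}
\def\sq{\mathsf q}
\def\sv{\mathsf v}
\def\sU{\mathsf U}
\newcommand{\tn}[1]{\lvert\!\lvert\!\lvert #1\rvert\!\rvert\!\rvert}
\newcommand{\step}[1]{\par\smallskip\noindent\textbf{#1}\ }
\numberwithin{equation}{section}

\begin{document}

\title[Failure of inviscid damping]{Failure of inviscid damping for smooth perturbations of Couette flow in the infinite channel}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q31, 35B40}
\keywords{Inviscid damping, Couette flow, 2D Euler equations}

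\begin{abstract}
We show that nonlinear inviscid damping near Couette flow in the infinite channel fails at every finite regularity. For each $s$ there are smooth, compactly supported, non-positive vorticity perturbations, arbitrarily small in $C^s$, whose vertical velocity stays bounded away from zero for all time. Previous examples in the channel were small only in $W^{s,p}$ with $s<1+\frac1p$, the range in which small traveling waves exist.

The shear stretches the perturbation into a thin unstable sheet, which we follow for a long but finite time. A comparison principle then shows that the energy bound by the instability is never released, whatever the later dynamics may be.
\end{abstract}
\maketitle

\section{Introduction}

Inviscid damping is the decay of velocity perturbations of a shear flow in an ideal fluid. Near Couette flow in periodic geometries, it holds for perturbations that are small in a strong enough Gevrey class \cite{BM,IJ1}. It fails below $H^{3/2}$, where there are nearby steady states and traveling waves \cite{LZ,CL}. Between these regimes vorticity norms can inflate \cite{DM}, but norm inflation does not decide whether the velocity eventually decays.

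Guo and Luo \cite{GL} recently showed that the sign of the perturbation matters in the infinite channel. Small nonnegative vorticity always damps, with no assumption on derivatives. Non-positive vorticity need not damp, but their examples are small only in $W^{s,p}$ with $s<1+\frac1p$. Above this exponent there are no small steady states or traveling waves \cite{GLQ}. Does enough smoothness restore damping for both signs?

We prove that no finite amount of smoothness does. On $\Om=\R\times[-1,1]$, the perturbation vorticity $\om$ of the Couette flow $(y,0)$ solves
\begin{equation}\label{euler}
\p_t\om+y\p_x\om+u\cdot\nabla\om=0,\qquad u=(-\p_y\psi,\p_x\psi),\qquad \Delta\psi=\om,\quad\psi|_{y=\pm1}=0 .
\end{equation}
Bounded and compactly supported data $\om_{in}$ generate a unique global Yudovich solution, which is smooth if the data are.

\subsection{Non-damping at every finite regularity}

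\begin{theorem}[Failure of inviscid damping]\label{main}
For every $s\in\mathbb N$ and $\varepsilon>0$ there is $\om_{in}\in C_c^\infty(\Om)$ with
\[
\om_{in}\le0,\qquad \supp\om_{in}\subset\{x^2+y^2\le\varepsilon^2\},\qquad \|\om_{in}\|_{C^s}\le\varepsilon,
\]
such that the solution of \eqref{euler} satisfies, for every $1\le p\le\infty$,
\begin{equation}\label{nodamp}
\inf_{t\ge0}\|u^y(t)\|_{L^p(\Om)}>0,\qquad \inf_{t\ge0}\ \sup_{x_0\in\R}\int_{|x-x_0|\le1}|\om(t)|\,dx\,dy>0 .
\end{equation}
The same holds for all non-positive data supported in the unit disc that are close enough to $\om_{in}$ in $L^\infty$.
\end{theorem}

To our knowledge, this is the first counterexample to inviscid damping near Couette flow, in a channel of either kind, above the regularity at which traveling waves disappear. We add three comments.
\begin{itemize}
\item \textbf{Sign dichotomy.} The data are small in every $W^{s,p}$, with or without weights. By \cite[Theorem 1.1]{GL}, the solution with data $-\om_{in}$ damps.
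\item \textbf{The vortices form dynamically.} The data satisfy $\int|u|^2+\int y^2\om<0$, so the Hamiltonian criterion of \cite{GL} does not apply to them.
\item \textbf{Scope.} The proof uses that vorticity can escape in $x$, and it does not settle the periodic problem. It also does not give data that are small in a Gevrey class.
\end{itemize}

\subsection{Background}

\subsubsection*{Damping and its limits}
The periodic Gevrey theory has been extended to monotone shears \cite{IJ2,MZ} and to vorticity that is flat at the walls \cite{HIZ}. For Sobolev data, damping is known on long finite time intervals \cite{GL2}, and that paper lists a counterexample at high regularity as open. On $\R^2$, non-positive vorticity never damps \cite{GL}. This is due to the logarithmic growth of the Green function, which the walls of the channel remove.

\subsubsection*{Sheared disturbances and kinetic models}
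The late-time instability of sheared disturbances was described by Haynes \cite{H}; see \cite{DHJS} for filaments under strain. Thin vorticity layers in a shear obey a Vlasov-type equation \cite{BDY}. For the screened Vlasov--Poisson equation on the line, small analytic or Gevrey-2 data disperse \cite{IRW,W}.

\subsection{Instability and persistence}
Put $f=-\om\ge0$. Particles move by $\dot x=y+u^x$, $\dot y=u^y$. If $y$ is read as a velocity, $f$ is a gas on the line with an attractive force of short range. Damping means that its potential energy $W=\frac12\|u\|_{L^2}^2$ tends to zero.

\subsubsection*{Instability}
A small blob is stretched into a sheet along $y=x/t$. A modulation at frequency $\eta$ in the variable $x/t$ grows like $t^\beta$, where $\beta$ increases with $\eta$. For large $\beta$, a seed that is tiny in $C^s$ becomes visible. We describe the sheet as a family of graphs, as in multi-stream formulations of Vlasov equations \cite{BEH}. We use analytic norms of the type introduced for vortex sheets in \cite{DR,CO}, and an approximate solution of high order in the spirit of \cite{Gr}.

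\subsubsection*{Persistence}
We do not follow the roll-up. Instead we compare the solution with a pressureless gas. The energy of this gas is convex in monotone Lagrangian variables \cite{McC}, so it can be made to reach any prescribed final state. The comparison functional is modeled on Graf's convex function in $N$-body scattering \cite{Graf}, and it uses the monotone projection known from sticky particles \cite{NS}. It controls a polynomially long time interval.

On longer intervals the drift $u^x$, which is singular near the walls, cannot be treated as an error. We remove it scale by scale within a maximum principle, using a selection argument similar to that of \cite{BP}.

\subsection{Organization}
\begin{itemize}
\item Section \ref{sec2} contains the kernel estimates and a virial inequality.
\item Section \ref{sec3} proves a non-damping criterion that is checked at a single time.
\item Section \ref{sec4} constructs solutions that satisfy it and proves Theorem \ref{main}.
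\end{itemize}

\section{Preliminaries}\label{sec2}

\subsection{Notation}
We write $z=(x,y)$, $\xi=x/t$ and $B(c,r)=[c-r,c+r]$. Throughout, $f=-\om$ is a nonzero compactly supported solution with $0\le f\le\ep$ and mass $M=\int f$. Both $\ep$ and $M$ are below a small universal constant. Set
\[
\rho=\int f\,dy,\quad W=\tfrac12\|u\|_{L^2}^2=\tfrac12\int\psi f,\quad K=\tfrac12\int(y-\xi)^2f,\quad E_0=\tfrac12\int y^2f-W .
\]
The quantities $M$, $\int yf$ and $E_0$ are conserved.

\subsection{Biot--Savart kernel}
With $r=x-x'$ and $\theta_\pm=\frac\pi2(y\pm y')$, we have $\psi=\int g(z,z')f(z')dz'$, where
\[
g=\frac1{4\pi}\log\frac{\cosh\frac{\pi r}2+\cos\theta_+}{\cosh\frac{\pi r}2-\cos\theta_-},\qquad
-\p_yg=\mathcal K_-+\mathcal K_+,\quad \mathcal K_\pm=\frac18\,\frac{\sin\theta_\pm}{\cosh\frac{\pi r}2\pm\cos\theta_\pm}.
\]
At $y=y'=0$ the Green function equals
\[
g_0(r)=\frac1\pi\sum_{i\ge1\text{ odd}}\frac{e^{-i\pi|r|/2}}i,\qquad\text{with}\quad |g_0'(r)|=\frac1{4\sinh\frac{\pi|r|}2},\quad \widehat{g_0}(k)=\frac{\tanh k}{2k}.
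\]
For a density $\rho$ on $\R$ let $\mathcal W[\rho]=\frac12\int\rho\,(g_0*\rho)$. The following facts are read off from these formulas; see also \cite[Lemma 2.1]{GL}.

The kernels $\p_xg$ and $\mathcal K_-$ are antisymmetric in $(z,z')$, and
\begin{equation}\label{k1}
0\le-\sgn(r)\,\p_xg\le|g_0'(r)|,\qquad|\mathcal K_-|\le|g_0'(r)|,\qquad \sup_{y,y'}\int e^{|r|}|\p_yg|\,dr\le C .
\end{equation}
We have $|\mathcal K_+|\le C/|z-z'|$ in the \emph{wall region} $\{|r|\le1,\ |y|,|y'|\ge\frac34\}$, and $|\mathcal K_+|\le Ce^{-|r|}$ outside it. For $d\le\frac12$,
\begin{equation}\label{k2}
\int\sup_{|y|,|y'|\le d}|g-g_0|\,dr\le Cd .
\end{equation}
Finally, since $g\le C\log(2+|z-z'|^{-1})$,
\begin{equation}\label{Wmax}
W\le CM^2\log(1/M),\qquad \int|u^x|^2f\le2\ep W .
\end{equation}

\subsection{A virial inequality}
The next lemma is a form of the Layzer--Irvine equation of cosmology \cite{L}. A related functional is used for positive vorticity on $\R^2$ in \cite{GL}.

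\begin{lemma}\label{vir}
If $K(T)\le W(T)$, then $K(t)\le W(t)$ for all $t\ge T$. If in addition $\liminf_{t\to\infty}W=0$, then $W(T')+\frac1{T'}\int_T^{T'}W\,dt\to0$ along a sequence $T'\to\infty$.
\end{lemma}
\begin{proof}
Let $E=W-K=-E_0+\int(\xi y-\frac12\xi^2)f$. Integration by parts gives $\int xu^yf=\|u^y\|_{L^2}^2-W$. Hence, by \eqref{Wmax},
\[
tE'=2K+\int(y-\xi)u^xf+\int xu^yf\ge2K-W-\sqrt\ep\,(K+W)\ge\tfrac12K-\tfrac54E .
\]
So $(t^{5/4}E)'\ge\frac12t^{1/4}K$, and $E$ stays nonnegative. It also follows that $\int_{T'/L}^{T'}W\le C_LT'W(T')$ for each $L>1$ and $T'\ge LT$. Since $W$ is bounded, the second claim follows.
\end{proof}

\section{A dynamical non-damping criterion}\label{sec3}

\subsection{Statement and reduction}
Fix a time $1\le T\le M^{-2}$ with $\supp f(T)\subset\{|x|\le2T\}$. Let $B\ge1$ and $0<\theta\le\frac1{2B}$. Let $\nu\in C^1(\R)$ and $\mathcal D\in C^2(\R)$, with $\supp\mathcal D\subset[-2T,2T]$, satisfy
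\begin{equation}\label{adm}
|\nu|\le\tfrac14,\qquad0\le T\nu'\le B,\qquad\mathcal D\ge0,\qquad\nu'\mathcal D=0,\qquad\tilde\rho:=\rho(T)+\mathcal D''\ge0 .
\end{equation}
Thus the sheet is cut into pieces on which $\nu$ is constant, and $\tilde\rho$ spreads the mass within each piece. Define
\[
\mathcal G=W(T)-\frac12\int(y-\nu(x))^2f(T)\,dz-(1+6\theta B)\,\mathcal W[\tilde\rho].
\]

\begin{theorem}[Non-damping criterion]\label{crit}
There is a universal $C_0$ such that, if $K(T)\le W(T)$ and
\[
\mathcal G>C_0\big(M^3+\ep M^2/\theta\big)\log^2(1/M),
\]
then $\inf_{t\ge0}W(t)>0$.
\end{theorem}

Let $[\xi]$ denote the truncation of $\xi$ to $[-\frac14,\frac14]$, and set
\[
\mathcal L(t)=\int\big([\xi]\,y-\tfrac12[\xi]^2\big)f\,dz,\qquad T_1=M^{-6},\quad T_2=M^{-8},\quad e_0=M^3\log^2(1/M).
\]

\begin{proposition}[Comparison]\label{PA}
For every $T'\ge2T$,
\[
\mathcal L(T')-E_0\ge\mathcal G-CM\frac T{T'}-\frac\ep{2\theta}\int_T^{T'}W\,\frac{dt}t .
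\]
\end{proposition}

\begin{proposition}[Rigidity of damping solutions]\label{PB}
If $K(T_1)\le W(T_1)$ and $\liminf_{t\to\infty}W=0$, then the average of $\mathcal L$ over $[T_1,T_2]$ is at most $E_0+Ce_0$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{crit}]
By Proposition \ref{PA} and \eqref{Wmax}, $\mathcal L-E_0\ge\mathcal G-CM^5-C\ep\theta^{-1}M^2\log^2(1/M)$ on $[T_1,T_2]$. For large $C_0$, Lemma \ref{vir} and Proposition \ref{PB} then exclude $\liminf W=0$. Since $W$ is continuous and positive, the theorem follows.
\end{proof}

\subsection{Proof of the comparison estimate}

\begin{proof}[Proof of Proposition \ref{PA}]
We regard the trajectories $x(t),y(t)$ as elements of $L^2(f(T)dz)$. For $v$ in this space, let $v^*\in L^2(0,M)$ be its nondecreasing rearrangement. Both spaces carry the notation $\langle\cdot,\cdot\rangle$, $\|\cdot\|$. Recall that $\langle v,w\rangle\le\langle v^*,w^*\rangle$ and $\|v^*-w^*\|\le\|v-w\|$. Put $X=x^*$.

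\step{Step 1: The end states.}
Let $\tilde X$ be the nondecreasing function on $(0,M)$ that pushes $dm$ forward to $\tilde\rho\,dx$. The primitives $\int_0^mX(T)$ and $\int_0^m\tilde X$ are the Legendre transforms of $\Psi(x)=\int(x-x')_+\rho(T,x')dx'$ and of $\Psi+\mathcal D$. Hence
\begin{equation}\label{order}
\int_0^m(X(T)-\tilde X)\ge0,
\end{equation}
with equality at $m=0$, at $m=M$, and at $m=\Psi'(x)$ whenever $\mathcal D(x)=0$. In particular, equality holds on $\supp d\nu^*$, where $\nu^*=\nu\circ X(T)$.

Each component of $\{\mathcal D>0\}$ has the same mass for $\rho(T)$ and $\tilde\rho$, and $\nu$ is constant on it. Off these components $X(T)=\tilde X$. Therefore $\nu^*=\nu\circ\tilde X$. With $\nu_1=[\xi(T')]$, define
\[
\uX(T)=\tilde X-\theta T\nu^*,\qquad\uX(T')=(1-\theta)T'\nu_1^* .
\]
Both are nondecreasing. The increments of $\uX(T)$ are at least $1-\theta B$ times those of $\tilde X$. Since $g_0$ and $\widehat{g_0}$ decrease on $(0,\infty)$,
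\begin{equation}\label{Wend}
\iint_{m'<m}g_0\big(\uX(T,m)-\uX(T,m')\big)\le\frac{\mathcal W[\tilde\rho]}{1-\theta B}.
\end{equation}

\step{Step 2: A pressureless gas.}
For $r\ge0$ let $g_n(r)$ be the sum of the first $n$ terms of $g_0$. Extend it to $r<0$ by its quadratic Taylor polynomial at $0$. Then $g_n$ is positive, decreasing and convex, and $g_n''$ is bounded. So
\[
\mathcal W_n(Y)=\iint_{m'<m}g_n\big(Y(m)-Y(m')\big)
\]
is convex on $L^2(0,M)$, with Lipschitz gradient. Let $\uX(t)$ minimize $\int_T^{T'}\frac12\|\dot Y\|^2+\mathcal W_n(Y)\,dt$ with the end states above. It is $C^2$ in time and solves
\[
\ddot\uX(m)=\int_0^mg_n'\big(\uX(m)-\uX(m')\big)dm'-\int_m^Mg_n'\big(\uX(m')-\uX(m)\big)dm' .
\]
For $m_1<m_2$, this shows that $\uX(m_2)-\uX(m_1)$ is concave in time wherever it is negative. It is nonnegative at $T$ and $T'$, so $\uX(t)$ is nondecreasing for all $t$. It is also bounded.

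The energy $\frac12\|\dot\uX\|^2-\mathcal W_n(\uX)$ is conserved. Put $\ux=\uX/t$ and $\underline E=\mathcal W_n(\uX)-\frac12\|\dot\uX-\ux\|^2$. The function $(1-\lambda|r|)e^{-\lambda|r|}$ has nonnegative Fourier transform, so $\langle\uX,\ddot\uX\rangle\ge-\mathcal W_n(\uX)$. As in Lemma \ref{vir}, this gives $t\underline E'\ge-\underline E$. Hence
\begin{equation}\label{coldE}
\underline E(T')\ge\frac T{T'}\underline E(T)\ge-\frac12\|\dot\uX(T)-(1-\theta)\nu^*\|^2-CM\frac T{T'} .
\end{equation}

\step{Step 3: The projection.}
Let $v(t)$ be the maximizer of the strongly concave functional
\[
v\longmapsto\langle v,\xi\rangle-\langle v^*,\ux\rangle-\tfrac12\|v\|^2\qquad\text{over }|v|\le\theta/4 .
\]
The law of $x(t)$ has no atoms, so $v$ is a nondecreasing function of $x(t)$. Comparing the maximizers at two times gives $\|\Delta v\|^2\le\langle\Delta v,\Delta\xi\rangle-\langle\Delta v^*,\Delta\ux\rangle$ for the increments. So $v$ and $v^*$ are Lipschitz in time, and for a.e.\ $t$,
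\begin{equation}\label{mono}
\|\dot v\|^2\le\langle\dot v,\dot\xi\rangle-\langle\dot v^*,\dot\ux\rangle,\qquad\langle\dot v,\xi-v\rangle=\langle\dot v^*,\ux\rangle .
\end{equation}
The identity holds because the functional at time $t$, evaluated at $v(t')$, is largest at $t'=t$.

Let $D(m)=\int_0^m(\xi^*-\ux-v^*)$. Extend any admissible nondecreasing $w$ by $\mp\theta/4$ to the left and right of $(0,M)$. Then $dw$ has mass $\theta/2$ on $[0,M]$, and $\langle w,D'\rangle=\frac\theta4D(M)-\int D\,dw$. So $v^*$ is characterized by the condition that its extended measure $dv^*$ lives on the set where $D$ is minimal. By \eqref{order}, $v(T)=\theta\nu$. Pointwise maximization gives $v(T')=\theta\nu_1$.

\step{Step 4: Comparison of the forces.}
For nondecreasing $Y$ define
\[
\sigma_n[Y](m_0)=\iint_{m'<m_0<m}\big|g_n'(Y(m)-Y(m'))\big| .
\]
Then $\langle v^*,\ddot\uX\rangle=-\int\sigma_n[\uX]\,dv^*$. By symmetrization, \eqref{k1} and $\rho\le2\ep$,
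\[
\langle v,u^y\rangle\ge-\int\sigma_n[X]\,dv^*-o_n,\qquad o_n=C\int_0^\infty(g_0-g_n)\,dr\to0 .
\]
Let $m_0\in\supp dv^*$ and $Y=\uX+tv^*(m_0)$. Since $D$ is minimal at $m_0$ and $v^*$ is monotone, $\int_{m_0}^m(X-Y)\ge0$ for every $m$, on either side of $m_0$. For $\lambda>0$, convexity and an integration by parts give
\[
\int_{m_0}^M\big(e^{-\lambda Y}-e^{-\lambda X}\big)\ge\lambda\int_{m_0}^Me^{-\lambda X}(X-Y)\ge0,
\]
because $e^{-\lambda X}$ is positive and nonincreasing. In the same way $\int_0^{m_0}e^{\lambda Y}\ge\int_0^{m_0}e^{\lambda X}$. As $|g_n'|$ is a positive combination of exponentials, $\sigma_n[X](m_0)\le\sigma_n[\uX](m_0)$. Therefore
\begin{equation}\label{force}
\langle v,u^y\rangle-\langle v^*,\ddot\uX\rangle\ge-o_n .
\end{equation}

\step{Step 5: The monotone quantity.}
Let $\mathcal A=\langle v,y\rangle-\langle v^*,\dot\uX\rangle-\frac12\|v\|^2$. We have $t\dot\xi=y+u^x-\xi$ and $t\dot\ux=\dot\uX-\ux$. By \eqref{mono}, \eqref{force} and \eqref{Wmax},
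\[
\mathcal A'\ge t\|\dot v\|^2-\langle\dot v,u^x\rangle-o_n\ge-\frac{\ep W}{2t}-o_n .
\]
Writing $v=\theta w$,
\[
\frac{\mathcal A}\theta=\langle w,y\rangle-\frac12\|w\|^2-\frac{\|\dot\uX\|^2-\|\dot\uX-(1-\theta)w^*\|^2}{2(1-\theta)} .
\]
The first two terms equal $\mathcal L(T')$ at time $T'$, and $E_0+W(T)-\frac12\|y-\nu\|^2$ at time $T$. By conservation of the energy of $\uX$, we obtain
\begin{multline*}
\mathcal L(T')-E_0\ge W(T)-\frac12\|y-\nu\|^2-\frac\ep{2\theta}\int_T^{T'}W\frac{dt}t-\frac{T'o_n}\theta\\
+\frac{\underline E(T')-\mathcal W_n(\uX(T))+\frac12\|\dot\uX(T)-(1-\theta)\nu^*\|^2}{1-\theta}.
\end{multline*}
Insert \eqref{Wend} and \eqref{coldE}, and let $n\to\infty$.
\end{proof}

\subsection{Momentum across moving lines}
For the rest of this section assume the hypotheses of Proposition \ref{PB}, and let $t\ge T_1$. By Lemma \ref{vir}, $K\le W\le CM^2\log(1/M)$.

Let $\phi(x)=\frac12e^{-|x|}$ and $\Phi=x_++\phi$, so that $\Phi''=\phi$. Define functions of $(t,c)$ by
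\begin{gather*}
\Theta=\int\Phi(x-ct)f,\qquad\Lambda=\int\Phi'(x-ct)(y-c)f,\qquad Q=\int\Phi'(x-ct)u^xf,\\
\Pi=\int\phi(x-ct)(y-c)^2f,\qquad R=\int e^{-|x-ct|/3}f .
\end{gather*}

\begin{lemma}\label{lines}
For $|c|\le\frac12$,
\[
\p_t\Theta=\Lambda+Q,\qquad\p_t\Lambda\ge\tfrac12\Pi-CR^2,\qquad|\p_c\Lambda|\le M+CtR,\qquad|Q|\le\sqrt{MW}.
\]
Moreover $Q=Q^r+Q^w$ with continuous $Q^r,Q^w$, where
\[
|\p_cQ^r|\le CtR^2,\qquad|\p_cQ^w|\le Ct(\Pi R)^{3/4},\qquad|Q^w|\le e_0 .
\]
\end{lemma}
\begin{proof}
The statements on $\p_t\Theta$, $\p_c\Lambda$ and $|Q|$ are immediate. Next,
\[
\p_t\Lambda=\Pi+\int\phi\,(y-c)u^xf+\int\Phi'u^yf .
\]
The middle term is at most $C\ep\Pi$ in absolute value, by an argument from \cite{GL}. In its Biot--Savart double integral, integrate first in $z'$ where $|y'-c|\le|y-c|$, and first in $z$ elsewhere. Then use the last bound in \eqref{k1} and $\phi(x)\le e^{|x-x'|}\phi(x')$. The last term is $O(R^2)$ after symmetrization, because
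\begin{equation}\label{pair}
\big(|\Phi'(x)-\Phi'(x')|+|\phi(x)-\phi(x')|\big)\,|g_0'(x-x')|\le Ce^{-(|x|+|x'|)/3}.
\end{equation}

We have $\p_cQ=-tq$ with $q=\iint\phi(x-ct)(\mathcal K_-+\mathcal K_+)f(z)f(z')$. Let $q^w$ be the contribution of $\mathcal K_+$ from the wall region. Set $Q^w=-t\int_0^cq^w$ and $Q^r=Q-Q^w$. By \eqref{pair} and the bound on $\mathcal K_+$, $|q-q^w|\le CR^2$.

For $i\in\mathbb Z$ let $w_i$ be the mass of $f$ in $\{|x-i|\le2,\ |y|\ge\frac34\}$. On that set $|y-c|\ge\frac14$, so
\[
|q^w|\le C\sum_ie^{-|i-ct|}w_i^{3/2}=C\sum_i\big(e^{-|i-ct|}w_i\big)^{3/4}\big(e^{-|i-ct|/3}w_i\big)^{3/4}\le C(\Pi R)^{3/4}.
\]
Finally, $\sum_{|i|\le3t/5}w_i\le CK$. Integrating the first bound in $c$ gives $|Q^w|\le CK^{3/2}+Ce^{-t/10}\le e_0$.
\end{proof}

We extend $Q^w$ to $|c|\ge\frac12$ by its end values.

\subsection{Proof of rigidity}

\begin{proof}[Proof of Proposition \ref{PB}]
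Let $\kappa>0$ be a small universal constant, fixed in Step 4, and take $M$ small in terms of $\kappa$. Let $\varphi_r$ be a standard even mollifier in $c$, supported in $[-r,r]$. Define
\[
r_j=10^{-j}r_0,\qquad\gamma_j=r_j^{1/8},\qquad e_j=10^{-4}\gamma_jr_j^2,
\]
where $r_0$ is chosen so that $e_0$ has its earlier value. The function $U=\Theta/t$ is convex in $c$, the measure $\mu_t=\p_c^2U\,dc$ has mass $M$, and $0\le U\le3M$ for $|c|\le\frac12$. Put
\[
Q^\sharp(t,c)=\min_{|c'|\le1/2}\Big(Q^r(t,c')+\frac\kappa2(c-c')^2\Big),\qquad S=Q^r-Q^\sharp\ge0 .
\]
Then $\p_c^2Q^\sharp\le\kappa$ and $|Q^\sharp|\le\sqrt{MW}+e_0$.

\step{Step 1: The barrier.}
Take $T'>T_2$ from the sequence in Lemma \ref{vir}, so large that $\frac1{T'}\int_{T_1}^{T'}\sqrt{MW}\le e_0$. With $r_*=CM/\kappa$, set
\[
\Gamma_0=\varphi_{r_*}*U(T')+256M(|c|-\tfrac14)_+^2+3e_0,
\]
so that $\Gamma_0''\le\kappa$ and $|\Gamma_0'|\le CM$. On $D_0=[T_1,T']\times[-\frac12,\frac12]$ define
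\[
H_0=\frac1t\Big(\Theta-\int_{T_1}^t(Q^\sharp+\varphi_{r_0}*Q^w)\,dt'-4\sqrt t-3MT_1\Big)-\Gamma_0 .
\]
Then $H_0\le0$ for $t=T_1$, for $|c|\ge\frac38$, and, by Jensen's inequality, for $t=T'$. We claim that
\begin{equation}\label{claim}
H_0\le e_0\quad\text{on }D_0 .
\end{equation}

\step{Step 2: The claim implies the proposition.}
Since $S\ge0$ and $\p_t\Theta=\Lambda+Q$, evaluating \eqref{claim} at $T_2$ gives
\[
\frac1{T_2}\int_{T_1}^{T_2}\Lambda\,dt\le\Gamma_0+Ce_0 .
\]
We integrate over $|c|\le\frac14$. The quantity $\mathcal C=\int_{-1/4}^0\int(y-c)f\,dz\,dc$ is conserved, and
\[
\int_{-1/4}^{1/4}\Lambda\,dc=\mathcal C+\mathcal L+O(M/t).
\]
Next, $\varphi_{r_*}*U-U$ is nonnegative, with integral at most $CMr_*^2\le CM^3$. From $(\xi-c)_+\le(y-c)_++|y-\xi|$ we get
\[
\int_{-1/4}^{1/4}U(T')\,dc\le\mathcal C+\frac12\int y^2f(T')+\sqrt{2MK(T')}+\frac M{T'} .
\]
The right side tends to $\mathcal C+E_0$ along our sequence. Since $T_1/T_2=M^2$ and $|\mathcal C|+|E_0|\le CM$, the proposition follows.

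\step{Step 3: Induction on scales.}
Suppose that \eqref{claim} fails. We construct nested rectangles $D_j=[a_j,b_j]\times I_j$ with $r_ja_j\ge\frac1{20}$, and functions $H_j$ on $D_j$, with the following properties.
\begin{itemize}
\item[(i)] $\p_t(tH_j)=\Lambda+S+(Q^w-\varphi_{r_j}*Q^w)-2t^{-1/2}-\Gamma_j(c)$, where $|\Gamma_j'|\le CM+2\sum_{i<j}\gamma_i$.
\item[(ii)] $\p_c^2(U-H_j)\le2\kappa+C\gamma_0+3\sum_{i<j}\gamma_i$.
\item[(iii)] $H_j$ attains its maximum $\lambda_j$ at a point $(t_j,c_j)$ with $B(c_j,4r_j)\subset I_j$, and $H_j<\lambda_j-e_j$ on $\p D_j$. If $j\ge1$, then $|c_j-c_{j-1}|\le r_{j-1}/100$.
\end{itemize}
These hold for $j=0$. Given stage $j$, let
\[
\tilde H=H_j-\gamma_j(c-c_j)^2,\qquad m(t)=\max_{c\in I_j}\tilde H(t,c).
\]
Let $(a,b)$ be the component of $\{m>\lambda_j-e_j\}$ that contains $t_j$. By (iii), $m(a)=m(b)=\lambda_j-e_j$. For $t\in[a,b]$, every maximizer $c(t)$ satisfies $|c(t)-c_j|\le r_j/100$. In Steps 4--7 we take $t\in[a,b]$, and constants do not depend on $j$ or $T'$.

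\step{Step 4: The density is small near $c_j$.}
We have $\p_c^2(U-\tilde H)\le3\kappa$. Taking a second difference at $c(t)$ gives
\[
\mu_t\big(B(c(t),r/2)\big)\le6\kappa r\qquad\text{whenever }B(c(t),r)\subset I_j .
\]
The same estimate holds at every earlier stage $i$, whose maximizer lies within $r_i/40$ of $c_j$. For $r_j\le r\le r_0/4$, use the stage with $r_i/40\le r\le r_i/4$. For $r_0/4\le r\le\frac1{40}$ use stage $0$, and for larger $r$ use $M\le\kappa$. We obtain $\mu_t(B(c_j,r))\le C\kappa r$ for all $r\ge r_j$.

Since $R\le Ce^{-t|\cdot|/3}*\mu_t$ and $1/t\le20r_j$, it follows that
\begin{equation}\label{light}
\sup_{B(c_j,r)}R+t\int_{B(c_j,r)}R\,dc\le C\kappa r\qquad(r\ge r_j),
\end{equation}
with $C$ independent of $\kappa$. For $c\in B(c_j,r_j)$ and $|c'|\le\frac12$, Lemma \ref{lines} now gives
\[
|Q^r(c)-Q^r(c')|\le C\kappa^2(r_j+|c-c'|)^2 .
\]
We fix $\kappa$ so that $C\kappa\le\frac14$ here. Then $0\le S\le Cr_j^2$ on $B(c_j,r_j)$. Since $\Pi\le CR$, the oscillations of $\Lambda$ and $Q^w$ on $B(c_j,3r_j)$ are at most $Cr_j$.

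\step{Step 5: The drift from the walls is small.}
Let a bar denote the average over $B(c_j,3r_j)$, and set
\[
N(t)=\bar\Lambda-2t^{-1/2}-\Gamma_j(c_j)-\lambda_j,\qquad h(t)=t\,(m(t)-\lambda_j).
\]
The function $h$ is Lipschitz. By (i), Lemma \ref{lines} and Step 4,
\begin{equation}\label{hN}
h'=N+O(r_j)\ \text{ a.e.},\qquad N'\ge\tfrac12\bar\Pi+t^{-3/2}-Cr_j/t .
\end{equation}
Also $-e_jt\le h\le0$, with equality on the left at $a$ and $b$.

For $t'=\min(2t,b)$ this gives $h(t')-h(t)\le e_j(t'-t)$, while $N\ge N(t)-Cr_j$ on $[t,t']$. Hence $N(t)\le Cr_j$. For $t''=\max(t/2,a)$ it gives $h(t)-h(t'')\ge-2e_j(t-t'')$, while $N\le N(t)+Cr_j$ on $[t'',t]$. Hence $N(t)\ge-Cr_j$. So
\begin{equation}\label{Nb}
|N|\le Cr_j\quad\text{on }[a,b].
\end{equation}
Multiplying the inequality in \eqref{hN} by $t$ and integrating by parts, we get $\int_a^tt'\,\bar\Pi\,dt'\le Cr_jt$. By Lemma \ref{lines}, H\"older's inequality and \eqref{light},
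\begin{equation}\label{wall}
\int_a^t\osc_{B(c_j,3r_j)}Q^w\,dt'\le C(r_j^2t)^{3/4}(r_j^3t)^{1/4}=Cr_j^{9/4}t .
\end{equation}

\step{Step 6: The next stage, if $r_ja\ge\frac12$.}
On $D_{j+1}=[a,b]\times B(c_j,r_j)$ put
\[
H_{j+1}=\tilde H-G,\qquad G=\frac1t\int_a^t(\varphi_{r_{j+1}}-\varphi_{r_j})*Q^w\,dt' .
\]
By \eqref{wall}, $|G|\le e_j/4$ and $|\p_c^2G|\le\gamma_j$. So (i) and (ii) hold, with $\Gamma_{j+1}=\Gamma_j+\gamma_j(c-c_j)^2$. We have $\lambda_{j+1}\ge\lambda_j-e_j/4$. On the other hand, $H_{j+1}\le\lambda_j-3e_j/4$ if $t\in\{a,b\}$ or $|c-c_j|\ge r_j/100$. This gives (iii).

\step{Step 7: The final contradiction.}
Since $r_jT'\to0$, we reach a stage with $\frac1{20}\le r_ja<\frac12$. Then $N'\ge\frac12t^{-3/2}$ for $t\le2a$, and \eqref{Nb} forces $b-a\le Ca^{1/2}$. By \eqref{light}, $R(t,c_j)\le C/t$. Hence $\Lambda(t,c_j)-2t^{-1/2}$ is increasing on $[a,b]$.

By (i), the function $t(\tilde H(t,c_j)-\lambda_j)$ is therefore convex, up to an error of size at most
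\[
\int_a^b\big(S+|Q^w-\varphi_{r_j}*Q^w|\big)(t,c_j)\,dt\le Cr_j^2a^{1/2}+Cr_j^{9/4}a\le\tfrac14e_ja .
\]
But it vanishes at $t_j\in(a,b)$ and is at most $-e_ja$ at $a$ and $b$. This is impossible, and \eqref{claim} is proved.
\end{proof}

\section{Instability of the sheared sheet}\label{sec4}

\subsection{The unstable solutions}
Fix smooth functions $p,\chi,b$ with values in $[0,1]$ and compact support in $(-1,1)$. We require $\int p=1$, $b\not\equiv0$, and $\chi=1$ on $\supp b$. We also require $|\chi^{(i)}|+|b^{(i)}|\le C^i(i!)^2$ for $i\ge1$.

Given $A\ge1$, a large integer $N$ and a small $\delta>0$, set
\begin{gather*}
\ep=\delta^N,\qquad\varrho=\ep\delta,\qquad\beta=N^3,\qquad\alpha=A/\beta,\qquad\eta=2\beta(\beta+1)/\varrho,\\
\ell=\sqrt{\log(1/\delta)},\qquad t_0=\ell/\ep,\qquad T=\eta/\ell,\qquad k=\eta/t .
\end{gather*}
For small $\delta$ we have $\delta^{-1/2}\le T/t_0\le\delta^{-1}$ and $\ell\le k\le\delta^{-1}$ on $[t_0,T]$. Unless stated otherwise, $\chi$ and $b$ are evaluated at $\xi/\delta^2$. Constants $C$ do not depend on $A$, $N$ or $\delta$, and $o(1)$ refers to $\delta\to0$ with the other parameters fixed.

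\begin{proposition}[Growth of the seed]\label{PC}
Let $s\in\mathbb N$ and $A\ge1$. For $N\ge N_0(s,A)$ and $\delta$ small, there is $f_{in}\in C_c^\infty(\Om)$ with $0\le f_{in}\le\ep$, $\supp f_{in}\subset\{|z|\le3\delta\}$ and $\|f_{in}\|_{C^s}\le\delta$, whose solution has the following form at time $T$. It is supported in $|\xi|\le2\delta^2$, and uniformly on this range
\begin{align}
\rho&=\frac\varrho T\big(\chi+\alpha b\cos\eta\xi+O(\alpha A/N)\big),\label{st1}\\
y-\xi&=\frac1\eta\big(-Ab\sin\eta\xi+O(A^2/N)\big)\qquad\text{on }\supp f(T).\label{st2}
\end{align}
\end{proposition}

We first deduce the main theorem.

\subsection{Proof of the failure of damping}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $A$ with $A\int b\ge\frac{\pi^2}6\int\chi+2$, where the integrals are those of the unscaled profiles. We then choose a small $\gamma$, a large $N$ and a small $\delta$, in this order. Let $f$ be given by Proposition \ref{PC}. Energies at time $T$ are measured in the unit $\mathcal E=\varrho\delta^2/\eta^2$. Note that $M\approx\varrho\delta^2$, that $T\le M^{-2}$, and that $\eta\xi=\ell x$ at time $T$.

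\step{Step 1: The test functions.}
Let $\mathsf s$ be smooth, odd and nondecreasing, with $\mathsf s(\vartheta+2\pi)=\mathsf s(\vartheta)+2\pi$ and $\mathsf s=0$ on $[\gamma-\pi,\pi-\gamma]$. Multiplying $1+\cos\vartheta$ by a cutoff, we find a smooth $2\pi$-periodic $\mathsf D\ge0$ with $\mathsf s'\mathsf D=0$ and $\|\mathsf D\|_{C^2}\le C$, such that $\mathsf D''=-\cos$ outside a set of measure $4\gamma$ in each period. Set
\[
\nu=\eta^{-1}\mathsf s(\ell x)\quad(|x|\le T/8),\qquad\mathcal D=\frac{\varrho\alpha}{T\ell^2}\,b\,\mathsf D(\ell x),\qquad\theta=\delta^{1/2}.
\]
With a suitable extension of $\nu$, conditions \eqref{adm} hold for some $B=B(\gamma)$. Moreover $\tilde\rho\ge\varrho/(2T)$ on $\supp\mathcal D$.

\step{Step 2: The kinetic term.}
The mean of $\frac12(\vartheta-a\sin\vartheta)^2$ over $(-\pi,\pi)$ is $\frac{\pi^2}6-a+\frac{a^2}4$. Put $\omega_*=A^2(\gamma^{1/2}+A/N)$. By \eqref{st1} and \eqref{st2},
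\[
\frac12\int(y-\nu)^2f(T)=\mathcal E\Big(\frac{\pi^2}6\int\chi-A\int b+\frac{A^2}4\int b^2+O(\omega_*)\Big).
\]

\step{Step 3: The potential term.}
Let $\rho_0=\varrho\chi/T$ and $\rho_1=\varrho\alpha b\cos(\ell x)/T$. We have
\[
\mathcal W[\rho]-\mathcal W[\tilde\rho]=-\int(g_0*\mathcal D'')\big(\rho+\tfrac12\mathcal D''\big).
\]
In $L^2$, both $\rho-\rho_0-\rho_1$ and $\mathcal D''+\rho_1$ have size at most $C(\gamma^{1/2}+A/N)\|\rho_1\|_{L^2}$. The formula for $\widehat{g_0}$ gives
\[
\|g_0*\mathcal D''\|_{L^2}\le\tfrac12\|\mathcal D'\|_{L^2}\le C\ell^{-1}\|\rho_1\|_{L^2},\qquad\|2\ell\,g_0*\rho_1-\rho_1\|_{L^2}=o(1)\|\rho_1\|_{L^2}.
\]
The contribution of $\rho_0$ is $-\int(g_0*\mathcal D)\rho_0''=o(\mathcal E)$. Finally, $\ell^{-1}\|\rho_1\|_{L^2}^2=(1+o(1))\beta(\beta+1)\alpha^2\mathcal E\int b^2$. Hence
\[
\mathcal W[\rho]-\mathcal W[\tilde\rho]=\frac{\|\rho_1\|_{L^2}^2}{4\ell}+O(\omega_*\mathcal E)=\mathcal E\Big(\frac{A^2}4\int b^2+O(\omega_*)\Big).
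\]

\step{Step 4: The criterion holds.}
The quantities $\mathcal W[\rho]$, $\mathcal W[\tilde\rho]$ and $\|\rho\|_{L^2}^2$ are all comparable to $\beta^2\ell\mathcal E$. Since $|y|\le3\delta^2$ on the support, \eqref{k2} gives $W(T)=\mathcal W[\rho]+o(\mathcal E)$. Also $\theta B\,\mathcal W[\tilde\rho]=o(\mathcal E)$, and $K(T)\le CA^2\mathcal E<W(T)$.

The terms $\frac{A^2}4\int b^2$ in Steps 2 and 3 cancel. Therefore
\[
\mathcal G\ge(2-C\omega_*-o(1))\,\mathcal E\ge\mathcal E .
\]
On the other hand, $M^3+\ep M^2/\theta\le C_N\delta^{1/2}\mathcal E$. So Theorem \ref{crit} applies, and $\inf_tW>0$.

The hypotheses of Theorem \ref{crit} hold with room to spare, and $f$ is Lipschitz on $[0,T]$. So they persist, with $2\ep$ in place of $\ep$, for nonnegative data supported in the unit disc and close to $f_{in}$ in $L^\infty$.

\step{Step 5: Proof of \eqref{nodamp}.}
Since $W\le\frac12M\|\psi\|_{L^\infty}$, we have $\|\psi(t)\|_{L^\infty}\ge c>0$ for all $t$. The bounds on $g$ then give the second statement in \eqref{nodamp}.

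As $\psi$ is uniformly Lipschitz, $\psi\ge c/2$ on a disc of fixed radius. On each horizontal line $\int\psi\,dx\le M$. So on each line through the disc, $\psi$ drops below $c/4$ within a fixed distance. Hence the integral of $|u^y|=|\p_x\psi|$ over a rectangle of fixed size is bounded below. This gives the first statement for every $p$.
\end{proof}

The rest of the section proves Proposition \ref{PC}.

\subsection{Sheet coordinates}
Let $I=[-2\delta^2,2\delta^2]$. For $\xi\in I$ and $\sigma\in[-1,1]$, we describe the vorticity by functions $\sn(t,\xi,\sigma)$, $\sq(t,\xi,\sigma)$ and $\sv(t,\xi)$, with $\sn$ supported in $\supp\chi$. Set
\begin{equation}\label{sheet}
h=\xi+\frac\beta\eta\sv+\frac\delta t\varsigma,\qquad\varsigma=\int_0^\sigma(1+\sq),\qquad f(t,t\xi,h)=\ep\,p(\sigma)\frac{\chi+\sn}{1+\sq},
\end{equation}
and $f=0$ elsewhere. Then $f\,dz=\varrho\,p\,(\chi+\sn)\,d\xi\,d\sigma$.

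Let $P=t(h-\xi)$, $J=\p_\sigma P=\delta(1+\sq)$ and $V=P/t^2+u^x/t$, with $u$ evaluated at $(t\xi,h)$. The graphs $y=h$ move with the fluid exactly when
\[
\mathcal R:=\p_tP+V\p_\xi P-tu^y+u^x=\p_tP+\p_\xi\Big(\frac{P^2}{2t^2}-\psi(t\xi,h)\Big)
\]
vanishes. Note that $\p_\sigma\mathcal R=\p_tJ+\p_\xi(JV)$. So \eqref{sheet} solves the Euler equations if $\mathcal R=0$ at $\sigma=0$, and if $J$ and $\chi+\sn$ solve the continuity equation with velocity $V$. With $\p=\eta^{-1}\p_\xi$, these conditions read
\begin{equation}\label{sys}
\begin{gathered}
t\p_t\sn+\beta\p\big((\chi+\sn)\mathsf u\big)=0,\qquad t\p_t\sq+\beta\p\big((1+\sq)\mathsf u\big)=0,\\
t\p_t\sv+\sv+\beta\mathsf u\,\p\sv=\frac\eta\beta(tu^y-u^x)\quad(\sigma=0),\qquad\mathsf u=\sv+\frac{\delta k}\beta\varsigma+\frac\eta\beta u^x .
\end{gathered}
\end{equation}

We let $\sU=(\sn,\sq,\sv)$ depend also on a periodic variable $\vartheta$, which is set equal to $\eta\xi$ at the end. Thus $\p=\p_\vartheta+\eta^{-1}\p_\xi$. Horizontal translation by $x$ becomes the shift $\tau_x$ of the arguments to $(\xi-x/t,\vartheta-kx)$. The Biot--Savart law becomes
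\begin{equation}\label{BS}
u=\frac\varrho t\iint\nabla^\perp g\big((x,h),(0,h')\big)\,\big[p\,\tau_x(\chi+\sn)\big](\sigma-\sigma')\,dx\,d\sigma',\qquad h'=(\tau_xh)(\sigma-\sigma').
\end{equation}
The factor in brackets vanishes near the boundary of the set on which $h'$ is defined. So the integrand extends by zero with no loss of regularity.

Let $n=\lceil\delta^{-3}\rceil$ and $\mu=N/4$. For $0\le l\le n$ and $F=\sum_jF_je^{ij\vartheta}$, define
\begin{gather*}
|G|_l=\sum_{i\le l}\frac{\delta^{6i}}{i!}\Big(\sup_{\xi,\sigma}|\p_\xi^iG|+\sup_{\xi,\sigma}|\p_\sigma\p_\xi^iG|\Big),\\
\|F\|_l=\sum_je^{l|j|/n}\sup_{t_0\le t\le T}\Big(\frac Tt\Big)^{(\beta-\mu)|j|}|F_j(t)|_l,\qquad\tn F_l=\|(T/t)^\mu F\|_l .
\end{gather*}
The norms $|\cdot|_l$ and $\|\cdot\|_l$ are submultiplicative, and shifts do not increase them. We have
\[
\|\p_\xi F\|_{l-1}+\|\p_\vartheta F\|_{l-1}\le\delta^{-10}\|F\|_l,\qquad|\chi|_n+|b|_n\le C,\qquad|\chi|_n\le1+C\delta .
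\]
A term is called \emph{negligible} if, on the complex ball $\|\sU\|_l<\frac1{10}$, it is a holomorphic function of $\sU$ with $\|\cdot\|_{l-2}$ norm at most $\delta^{N-C}$. Note that $1/\eta$ and $1/t$ are at most $\delta^N$.

Write $\bar\sn=\int p\,\sn\,d\sigma$, and let $\mathsf He^{ij\vartheta}=i\sgn(j)e^{ij\vartheta}$.

\begin{lemma}[Velocity of the sheet]\label{vel}
The terms $\eta u^x$ and $\eta\,\p u^x$ are negligible. Up to a negligible term,
\[
\frac\eta\beta\,tu^y=(\beta+1)\mathsf H\bar\sn+k^{-1}\mathsf M\bar\sn,
\]
where $\mathsf M$ multiplies the $j$th harmonic by a function $\mathsf M_j(t,\xi)$ with $|\mathsf M_j|_n\le C\beta$.
\end{lemma}
\begin{proof}
With $d=h-h'$, write
\[
\nabla g=-\frac{\mathbf 1_{|x|\le1}}{2\pi}\,\frac{(x,d)}{x^2+d^2}+\mathcal K(x,h,h').
\]
The kernel $\mathcal K$ is holomorphic for $|h|,|h'|\le\frac14$ and bounded by $Ce^{-|x|}$. Note that $\|h\|_l\le C\delta^2$. By the fundamental theorem of calculus,
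\[
d=x\mathsf d_1+d_0(1+\mathsf d_2),\qquad d_0=\delta\sigma'/t .
\]
Here $\mathsf d_1$ is an average of shifts of $k\p h$, and $\mathsf d_2$ is $\tau_x$ applied to an average of $\sq$. So $\|\mathsf d_1\|_{l-1}\le\delta^{N-C}$ and $\|\mathsf d_2\|_l\le\frac1{10}$. A Neumann series gives
\[
\|(x\pm id)^{-1}\|_{l-1}\le C\big(|x|+\delta|\sigma'|/T\big)^{-1}.
\]
The right side has integral at most $C\log T$ over $|x|\le1$, $|\sigma'|\le2$. Hence $\|tu/\varrho\|_{l-1}\le C\log T$, which proves the claim on $u^x$.

For $tu^y/\varrho$ we make four replacements, each with negligible error.
\begin{enumerate}
\item In $\mathcal K$, replace $h$ and $h'$ by $\xi$. The integrand changes by at most $\delta^{N-C}(1+|x|)e^{-|x|}$.
\item In the singular part, drop $x\mathsf d_1$. The integrand changes by at most $C\|\mathsf d_1\|_{l-1}(|x|+\delta|\sigma'|/T)^{-1}$.
\item Replace $x/(x^2+d_0^2(1+\mathsf d_2)^2)$ by $\mathrm{p.v.}\,1/x$. The error has the form $\mathrm{p.v.}\int x^{-1}\tau_x\mathcal F\,dx$, where $\mathcal F$ is even in $x$ and $\|\mathcal F\|_l\le C\min(1,(t_0x)^{-2})$. By symmetry, $\tau_x$ may be replaced by $\frac12(\tau_x-\tau_{-x})$, which gains a factor $\delta^{-C}|x|$. So the error is at most $\delta^{-C}/t_0$.
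\item Now the kernel is $g_\xi'(x)$, where $g_\xi(x)=g((x,\xi),(0,\xi))$. In $\tau_x(\chi+\bar\sn)$, drop the shift of $\xi$. The error is at most $\delta^{-C}/t_0$, since $xg_\xi'$ is integrable.
\end{enumerate}
What remains multiplies the $j$th harmonic of $\chi+\bar\sn$ by $\mathrm{p.v.}\int g_\xi'(x)e^{-ijkx}dx$. This vanishes for $j=0$. For $j\ne0$ it equals $\frac i2\sgn j+O(1/k)$, because $g_\xi'+\frac1{2\pi x}$ tends to zero and has an integrable derivative. The bound is uniform for complex $|\xi|\le\frac18$, so it holds in $|\cdot|_n$. Since $\eta\varrho/\beta=2(\beta+1)$, the lemma follows.
\end{proof}

\subsection{Proof of the growth of the seed}

\begin{proof}[Proof of Proposition \ref{PC}]
By Lemma \ref{vel}, the system \eqref{sys} takes the form $t\p_t\sU=\mathsf L\sU+\mathcal N(\sU)$, with
\begin{align*}
\mathsf L\sU&=\big(-\beta\chi\p_\vartheta\sv,\ -\beta\p_\vartheta\sv,\ -\sv+(\beta+1)\mathsf H\bar\sn\big),\\
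\mathcal N(\sU)&=-\beta\p_\vartheta\big(\sn\sv,\sq\sv,\tfrac12\sv^2\big)-\delta k\,\p_\vartheta\big((\chi+\sn)\varsigma,(1+\sq)\varsigma,0\big)+k^{-1}(0,0,\mathsf M\bar\sn)+\mathsf R(\sU),
\end{align*}
where $\mathsf R$ is negligible. Since $\chi b=b$, the linear equation has the solution
\[
\sU^0=\alpha(t/T)^\beta\,b\,(\cos\vartheta,\cos\vartheta,-\sin\vartheta),\qquad\tn{\sU^0}_n\le C\alpha .
\]

\step{Step 1: The linear flow.}
Let $\mathsf S_j(t,t')$ be the propagator of $t\p_t-\mathsf L$ on the $j$th harmonic. In the norm $|\cdot|_l$, for $t\ge t'$,
\[
|\mathsf S_0|\le1,\qquad|\mathsf S_{\pm1}|\le C(t/t')^\beta,\qquad|\mathsf S_j|\le C(t/t')^{3\beta|j|/4}\quad(|j|\ge2).
\]
Indeed, for $|j|=1$ the quantity $\max(|\sn_j|_l,|\sq_j|_l,|\sv_j|_l)$ grows in $\log t$ at a rate of at most $\beta(1+C\delta)$. For $|j|\ge2$, use $\max(|\sn_j|_l,|\sq_j|_l,\sqrt2|\sv_j|_l)$ instead.

Put $\mathcal IF=\int_{t_0}^t\mathsf S(t,t')F(t')\,dt'/t'$. With the weights of $\tn\cdot_l$ included, the propagator is bounded by $C$ for $|j|\le1$ and by $C(t'/t)^{\beta|j|/8}$ for $|j|\ge2$. So for any scalar function $w(t)\ge0$,
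\begin{equation}\label{duh}
\tn{\mathcal I(wF)}_l+\tn{\mathcal I(w\p_\vartheta F)}_l\le C\Big(\int_{t_0}^Tw\,\frac{dt}t+\frac{\sup w}\beta\Big)\tn F_l .
\end{equation}

\step{Step 2: An approximate solution.}
We apply \eqref{duh} to the terms of $\mathcal N$, on the ball $\tn\sU_l\le C\alpha$.
\begin{itemize}
\item For the quadratic term, take $w=\beta(t/T)^\mu$. The Lipschitz constant is at most $C\alpha\beta/\mu\le CA/N$.
\item For the next two terms, take $w=\delta k$ and $w=\beta/k$. The Lipschitz constants are at most $C\beta^2/\ell=o(1)$. Both terms vanish at $\sU=0$.
\item By Cauchy's estimates and $(T/t_0)^\mu\le\delta^{-N/4}$, the term $\mathcal I\mathsf R$ is bounded and Lipschitz from $\tn\cdot_l$ to $\tn\cdot_{l-2}$, with constants $O(\delta^{N/2})$.
\end{itemize}
For large $N$, the iterates $\sU^{i+1}=\sU^0+\mathcal I\mathcal N(\sU^i)$ therefore satisfy
\[
\tn{\sU^i-\sU^0}_{n-2i}\le C\alpha A/N,\qquad\tn{\sU^{i+1}-\sU^i}_{n-2i-2}\le2^{-i}.
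\]
They are real, and their first components are supported in $\supp\chi$. Let $\sU$ be the iterate with $i=\lfloor n/4\rfloor$. It solves \eqref{sys} up to errors of size $e^{-c\delta^{-3}}$, and $\sU(t_0)=\sU^0(t_0)$.

Let $f^{a}$ be given by \eqref{sheet} with $\vartheta=\eta\xi$. The set of points $(t\xi,h)$ lies in the strip $|ty-x|\le1$, since $|P|\le CA/\ell+2\delta$. The function $f^a$ is Lipschitz, with $|\nabla f^a|\le C_N\ep t/\delta$. Integrating $\p_\sigma\mathcal R$ in $\sigma$ shows that $\mathcal R=O(e^{-c\delta^{-3}})$ for all $\sigma$. So $f^a$ solves the Euler equations up to an error $O(e^{-c\delta^{-3}})$ in $L^\infty$.

\step{Step 3: The exact solution on $[t_0,T]$.}
Let $f$ be the solution with $f(t_0)=f^a(t_0)$. With $\mathsf a=\alpha(t_0/T)^\beta$, this state is
\begin{equation}\label{t0}
f(t_0)=\ep\,\chi\;p\Big(\frac{(t_0y-x)/\delta+\beta t_0(\eta\delta)^{-1}\mathsf a\,b\sin\eta\xi}{1+\mathsf a\,b\cos\eta\xi}\Big).
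\end{equation}
It is smooth and takes values in $[0,\ep]$.

As long as $\supp f$ stays in the region $\{\xi\in I,\ |\sigma|<1\}$, the difference $f-f^a$ is supported in $|ty-x|\le1$. Its velocity is then bounded by $Ct^{-1}\log T\,\|f-f^a\|_{L^\infty}$. Hence
\[
\frac d{dt}\|f-f^a\|_{L^\infty}\le C_N\frac{\ep\log T}\delta\|f-f^a\|_{L^\infty}+e^{-c\delta^{-3}}.
\]
Since $\ep T\delta^{-1}\log T\le C_N\delta^{-2}\ell$, we get $\|f-f^a\|_{L^\infty}\le e^{-c'\delta^{-3}}$.

Along a fluid particle, the label $\sigma$ therefore changes by an exponentially small amount. Its coordinate $\xi$ changes by $O(\delta^{N-C})$. So the support does not leave the region before time $T$. As $\delta/T=o(1/\eta)$, the estimate of $\sU-\sU^0$ gives \eqref{st1} and \eqref{st2}.

\step{Step 4: Back to time zero.}
Put $Z=(ty-x)/\delta$, $Y=y/\delta^2$ and $F(t,Z,Y)=f/\ep$. Then $F$ is transported by the divergence-free field
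\[
\mathsf V[F]=\big(\delta^{-1}(tu^y-u^x),\ \delta^{-2}u^y\big)=\delta^{-3}(\p_Y\psi,-\p_Z\psi).
\]
Let $F_0=p(Z)\chi(Y)$, with the unscaled profile $\chi$, and let $G=F-F_0$. We work in $H^{s+3}$ on the square $\mathcal S=[-2,2]^2$, and constants may now depend on $s$. In \eqref{t0} we have $\mathsf a\le\delta^{\beta/2}$ and $\xi/\delta^2=Y-Z/(\delta t_0)$, and each derivative costs at most $\eta\le\delta^{-N-2}$. So $\|G(t_0)\|_{H^{s+3}}\le C\delta^{N-1}$ for large $N$.

In the original variables, $\mathcal S$ lies in a strip of width $d=4\min(\delta^2,\delta/t)$, and its vertical sections have length at most $d$. For $F$ supported in $\mathcal S$ and every $m$, we claim that
\begin{equation}\label{strip}
\|\psi\|_{H^m(\mathcal S)}+\|u\|_{H^m(\mathcal S)}\le C_m\,\ep\,d\,\|F\|_{H^m}.
\end{equation}
Take a smooth cutoff $\zeta$ equal to $1$ near $0$. Split each kernel into $\zeta(x-x')$ times the planar kernel, and a smooth part that decays exponentially.

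For $m=0$, Schur's test handles $\psi$ and the smooth part of $u$. The planar Biot--Savart operator has norm at most $Cd$ on $L^2$ of a strip of width $d$, because its kernel becomes bounded after a Fourier transform along the strip. Writing $\zeta(x-x')$ as a Fourier integral shows that the cutoff preserves this bound. For $m\ge1$, note that $\p_Z=-\delta\p_x$ and $\p_Y=\delta^2(\p_y+t\p_x)$ commute with convolutions. Their commutators with the smooth part are again smooth kernels, bounded uniformly in $t$. This proves \eqref{strip}.

We use the first formula for $\mathsf V$ on $G$ and the second on $F_0$. This gives
\[
\|\mathsf V[F]\|_{H^{s+3}}\le C\ep\|G\|_{H^{s+3}}+\frac{C\ep\delta^{-2}}{1+t}.
\]
While $\supp F$ stays inside $\mathcal S$, the standard energy estimate reads
\[
\Big|\frac d{dt}\|G\|_{H^{s+3}}\Big|\le C\|\mathsf V[F]\|_{H^{s+3}}\big(1+\|G\|_{H^{s+3}}\big).
\]
Since $\ep t_0=\ell$, a continuity argument backward from $t_0$ yields
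\[
\|G\|_{H^{s+3}}\le Ce^{C\ell}\delta^{N-2}\log t_0\le\delta\qquad\text{on }[0,t_0].
\]
Particles move by at most $C\ell\delta$ in $(Z,Y)$, so the support does stay inside $\mathcal S$. Thus $f_{in}=\ep F(0,-x/\delta,y/\delta^2)$ is supported in $\{|z|\le3\delta\}$, and $\|f_{in}\|_{C^s}\le C\delta^{N-2s}\le\delta$.
\end{proof}

\end{document}
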